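\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\0}{\bar 0}
\newcommand{\1}{\bar 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\OSp}{\operatorname{OSp}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

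\begin{document}
\title[Hodge structures and tensor products]{Hodge Structures and Tensor Products for Orthosymplectic Lie Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite dimensional simple module for $\GL(m|n)$ or $\OSp(m|2n)$ carries a polarized Hodge structure. It follows that the monodromy filtration of the Casimir element on any tensor product of simple modules has semisimple layers. For $\OSp(m|2n)$ we then classify the indecomposable summands of all such tensor products, including those of superdimension zero. Their multiplicities are expressed through tensor product multiplicities for linearly reductive supergroups and integers given by a recursion of Kazhdan--Lusztig type. The same recursion computes the layers, the Loewy length and the projective summands of every tensor product of simple modules.
\end{abstract}
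\maketitle

\section{Introduction}

\subsection{} By a theorem of Chevalley, a tensor product of finite dimensional simple modules for a complex Lie algebra is semisimple, so characters suffice to decompose it. Both statements fail for Lie superalgebras, whose module categories are usually wild. Boe, Kujawa and Nakano \cite{BKN} approached the tensor structure through tensor triangular geometry and classified the thick tensor ideals of the stable category of $\mathfrak{gl}(m|n)$. Such a classification says which modules can be built from a given one. Behind it lies the Clebsch--Gordan problem: which indecomposable modules occur in a tensor product of simple modules, and how often?

\subsection{} In low rank one can compute directly, as in \cite{GQS}. In defect one, Entova-Aizenbud, Serganova and Sherman \cite{ESS} describe the tensor structure modulo projectives by a Green correspondence. The summands of tensor powers of the natural module are understood through Deligne's category \cite{CH,HNS}. For arbitrary simple modules in arbitrary rank, the closest earlier work is that of Heidersdorf and Weissauer \cite{HW}. They treat the general linear supergroup, discard all summands of superdimension zero, and raise the problem for the other basic supergroups.

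The goal of this paper is to treat $G=\OSp(m|2n)$ for all $m$ and $n$ without discarding any summand. The main tool is a replacement for Weyl's unitary trick. Simple modules are rarely unitary, but their invariant Hermitian forms turn out to polarize Hodge structures, and this property passes to tensor products.

\subsection{} Section~\ref{S:prelim} fixes notation and states the results we need from Hodge theory. In Section~\ref{S:hodge} we show that the Casimir element generates a variation of Hodge structure on a punctured disc. Its limit provides Hodge structures on all simple modules and the following form of Chevalley's theorem (Theorem~\ref{T:chevalley}). On any tensor product of simple modules the monodromy filtration of the Casimir element has semisimple layers. In particular, the tensor product is semisimple exactly when the Casimir element is diagonalizable on it.

In Section~\ref{S:class} we classify the indecomposable summands (Theorem~\ref{T:class}). They are modules $X(k,\rho,L')$, where $k$ lies between $0$ and the defect, $\rho$ is an irreducible representation of a linearly reductive supergroup $H_k$, and $L'$ is a simple module for $\OSp(m-2k|2n-2k)$. The multiplicity of $X(k,\rho,L')$ in $L_1\otimes\dots\otimes L_s$ is
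\[
\sum_{L_1',\dots,L_s'}[\,U(L_1,L_1')\otimes\dots\otimes U(L_s,L_s'):\rho\,]\;p(L_1',\dots,L_s';L').
\]
Here the $H_k$-modules $U(L_i,L_i')$ are multiplicity spaces for the Duflo--Serganova functor, and $p$ counts projective summands.

In Section~\ref{S:proj} we compute the integers $p$, together with all the layers of the monodromy filtration (Theorem~\ref{T:recursion}). The answer is a recursion on the rank, in which each step is a division with remainder in a free $\Z[u]$-module. Its only inputs are known data about tensor powers of the natural module.

One point is left open. The supergroups $H_k$, which are the analogues of the groups studied in \cite{HW}, are defined by Tannaka duality, and we do not identify them explicitly. The results of Sections~\ref{S:hodge} and~\ref{S:proj} do not involve them.

\subsection{} Several ideas come from elsewhere. Hodge structures with two steps are essentially the grade star representations of \cite{SNR}, and the use of Hodge theory to control indefinite invariant forms is due to Schmid and Vilonen \cite{SV} for real reductive groups. The flow in Section~\ref{SS:flow} is a moment map flow of the kind related to Lie superalgebras in \cite{Bi}. Lemma~\ref{L:scalar} adapts King's trace argument \cite{Ki}, and the computation in Proposition~\ref{P:radical} is Kuga's lemma \cite{BW}. The classification is modelled on that of trivial source modules for finite groups \cite{Br}; compare \cite{ESS}.

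\section{Preliminaries}\label{S:prelim}

\subsection{Supergroups and the Casimir Element}\label{SS:notation}
Let $V$ be a finite dimensional complex superspace with a positive definite Hermitian product, linear in the first variable, for which $V_{\0}\perp V_{\1}$. Write $\dagger$ for adjoints and give spaces of operators the Hilbert--Schmidt product. We realize $\OSp(V)$ as the full stabilizer of the form $\langle w,\kappa w'\rangle$, where $\kappa$ is even and antiunitary, with $\kappa^2=1$ on $V_{\0}$ and $\kappa^2=-1$ on $V_{\1}$. Thus $\OSp(m|2n)_{\0}=\operatorname{O}(m)\times\operatorname{Sp}(2n)$.

In Sections~\ref{S:prelim} and~\ref{S:hodge}, $G$ is $\GL(V)$, $\OSp(V)$, or a product of such supergroups acting on an orthogonal sum $V$. Put $\fg=\operatorname{Lie}G$. Let $\FF(G)$ be the category of finite dimensional $G$-modules and even morphisms. Multiplicities and lists of modules are always taken up to the parity shift $\Pi$. The category $\FF(G)$ is Frobenius \cite{BKN3}, and $P(L)$ denotes the projective cover of a simple module $L$. A \emph{tensor module} is a summand of a finite direct sum of tensor products of copies of $V$, $V^*$ and $\Pi\C$. Every module is a subquotient of a tensor module, so every projective module is a tensor module.

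Write an odd operator on $V$ as $a=a^++a^-$, with $a^+:V_{\0}\to V_{\1}$ and $a^-:V_{\1}\to V_{\0}$, and set
\[
Ja=(a^+)^\dagger-(a^-)^\dagger .
\]
Then $J$ is antiunitary and $J^2=-1$. It preserves $\fg_{\1}$, since in the orthosymplectic case $Ja=\kappa^{-1}a\kappa$. Let $b$ run over an orthonormal basis of $\fg_{\1}$. Let $e$ run over an orthonormal basis of $\fg_{\0}$ contained in $\End V_{\0}\cup\End V_{\1}$, and put $\epsilon_e=1$ or $-1$ accordingly. The invariant tensor given by the supertrace form is
\begin{equation}\label{E:tensor}
\sum_e\epsilon_e\,e\otimes e^\dagger+\sum_b b\otimes Jb .
\end{equation}
The first sum is symmetric and the second is antisymmetric. Multiplying gives the Casimir element $\Omega=\Omega_0+\Omega_1$, where $\Omega_0=\sum\epsilon_eee^\dagger$ and $\Omega_1=\sum b\,Jb$. It has rational eigenvalues on every module. We write $N$ for its nilpotent part.

\subsection{Monodromy Filtrations}\label{SS:monodromy}
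A nilpotent operator $N$ on a finite dimensional space determines a unique finite increasing filtration $W=W(N)$ such that $NW_j\subseteq W_{j-2}$ and $N^j:\gr_j\to\gr_{-j}$ is bijective for $j\ge0$. The primitive part $P_j$ is the kernel of $N^{j+1}$ on $\gr_j$. Put $u=v+v^{-1}$ and
\[
\ch(N)=\sum_j(\dim\gr_j)\,v^j\in\Z[u].
\]
A Jordan block of size $j+1$ contributes a monic polynomial of degree $j$, and the value at $u=2$ is the dimension.

On a $G$-module, $W$ and $\gr$ refer to the nilpotent part of $\Omega$ unless stated otherwise. Let $K_u(G)$ be the free $\Z[u]$-module on the simple modules, and set
\[
[M]_u=\sum_jv^j[\gr_jM]\in K_u(G).
\]
The coefficient of $[L]$ is $\ch(N)$ for the action of $N$ on the space of even and odd homomorphisms $P(L)\to M$.

\subsection{Degenerations of Hodge Structures}\label{SS:schmid}
Let $M$ be a superspace with a nondegenerate even sesquilinear form $S$, Hermitian on $M_{\0}$ and skew-Hermitian on $M_{\1}$. For a decreasing filtration $F$ by subsuperspaces put $\bar F_p=(F^{p+1})^\perp$ and $M_p=F^p\cap\bar F_p$. Call $F$ \emph{polarized} if $M=\bigoplus M_p$, each $M_p$ has parity $p$, and $i^{-p}S$ is positive definite on $M_p$. These positive forms define the Hodge norm. Up to indexing, $M_{\0}$ and $M_{\1}$ are then polarized complex Hodge structures.

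Suppose that $\Omega$ is an even $S$-self-adjoint operator with rational eigenvalues and nilpotent part $N$, that $\Omega F^p\subseteq F^{p-2}$, and that $F_t=e^{t\Omega}F$ is polarized for all $t\ge0$. Since $e^{i\theta\Omega}$ preserves $S$, the map $\tau\mapsto e^{\tau\Omega}F$ on $\operatorname{Re}\tau>0$ defines a polarized variation of Hodge structure on a punctured disc. The monodromy is unipotent if we use the coordinate $e^{-\tau/q}$, with $q$ a common denominator of the eigenvalues. Put $F_\infty=\lim_{t\to\infty}e^{t(\Omega-N)}F$. We use the following theorems.

\begin{itemize}
\item[(S1)] \cite[Theorem 6.16]{Sch} The induced filtrations give a grading
\[
\gr_jM=\bigoplus_pF_\infty^p\cap\bar F_{\infty,p-2j},
\]
and $N$ lowers $p$ by $2$. The filtration $F_\infty$ on $P_j$ is polarized by $S(-,N^j-)$, up to a sign depending on $j$.
\item[(S2)] \cite[Theorem 6.6]{Sch} A vector $w$ lies in $W_j$ if and only if its Hodge norm for $F_t$ satisfies $\|w\|_t^2=O(t^j)$ as $t\to\infty$.
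\item[(S3)] \cite[Theorem 3.3]{CK}, \cite{CKS} Let $\Omega',\Omega''$ be two commuting operators of this kind, with $e^{t'\Omega'+t''\Omega''}F$ polarized for all $t',t''\ge0$. Then $W(N'+N'')$ induces on $\gr_j^{W(N')}M$ the monodromy filtration of $N''$ centered at $j$.
\end{itemize}
The complex case reduces to the real case by adding the conjugate variation. Direct proofs of (S1) and (S2) for complex variations are in \cite{SS}.

We also need Deligne's theorem on mixed Hodge complexes \cite[Scholie 8.1.9]{De1}. After reindexing it gives the following.
\begin{itemize}
\item[(S4)] Let $C^0\to C^1\to\cdots$ be a complex of finite dimensional superspaces with odd differential $d$ and filtrations satisfying $dW_j\subseteq W_j$, $dF^p\subseteq F^{p-1}$ and $d\bar F_p\subseteq\bar F_{p+1}$. Assume that $\gr_jC=\bigoplus_pF^p\cap\bar F_{p-2j}$, with the $p$th summand of parity $p$, and that $d$ is strict for $F$ and $\bar F$ on each $\gr_jC$. Then $H^0(C)$ is a mixed Hodge substructure of $C^0$. In particular, $\gr_jH^0(C)$ is a graded subspace of $\gr_jC^0$.
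\end{itemize}

\section{Hodge Structures and the Semisimplicity Theorem}\label{S:hodge}

\subsection{Hodge Structures on Modules}\label{SS:defhodge}
We begin with the notion that replaces unitarity.

\begin{defn}
A \emph{Hodge structure} on $M\in\FF(G)$ is a positive definite Hermitian product and an orthogonal grading $M=\bigoplus_{p\in\Z}M_p$, with $M_p$ of parity $p$, such that
\begin{itemize}
\item[(i)] $G_{\0}$ preserves each $M_p$, and its compact form $G_{\0}\cap\operatorname{U}(V)$ acts unitarily;
\item[(ii)] each $a\in\fg_{\1}$ acts as $a^++a^-$, with $a^\pm$ of degree $\pm1$, and $(a^+)^\dagger=(Ja)^-$.
\end{itemize}
A module is \emph{pure} if it is a summand of a module admitting a Hodge structure.
\end{defn}

Since $J^2=-1$, condition (ii) also gives $(a^-)^\dagger=-(Ja)^+$. The module $V$ has a Hodge structure in degrees $0$ and $1$, and $\Pi\C$ has one in degree $1$. Direct sums and tensor products inherit Hodge structures. So does $M^*$, with $(M_p)^*$ placed in degree $p$. Hence all tensor modules are pure.

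Given a Hodge structure, put $F^p=\bigoplus_{q\ge p}M_q$ and $S(w,w')=i^p\langle w,w'\rangle$ for $w\in M_p$. The form $S$ is invariant under the compact form, $F$ is $G_{\0}$-stable and polarized, and
\begin{equation}\label{E:SF}
S(aw,w')=iS(w,(Ja)w'),\qquad aF^p\subseteq F^{p-1}\qquad(a\in\fg_{\1}).
\end{equation}
Conversely, any pair $(S,F)$ with these properties comes from a Hodge structure. Indeed, \eqref{E:SF} gives $a\bar F_p\subseteq\bar F_{p+1}$, so $a$ has components of degree $\pm1$ only, and the first identity in \eqref{E:SF} becomes (ii).

By \eqref{E:SF}, $\Omega$ is $S$-self-adjoint. Write $\Omega=\Omega^-+B+\Omega^+$ in degrees $-2,0,2$, and set $Q_b=b^+$. Since the $Jb$ also form an orthonormal basis,
\begin{equation}\label{E:moment}
B=\Omega_0+\sum_b(Q_bQ_b^\dagger-Q_b^\dagger Q_b),\qquad(\Omega^+)^\dagger=-\Omega^-.
\end{equation}

\begin{lemma}\label{L:scalar}
If $M$ has a Hodge structure and $\Omega$ acts by a scalar $c$, then $M$ is an orthogonal direct sum of simple graded submodules.
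\end{lemma}

\begin{proof}
Let $A$ be a submodule, and let $A'$ be the sum over $p$ of the projections of $A\cap F^p$ to $M_p$. Then $A'\cong A$ as $G_{\0}$-modules, and $A'$ is stable under all $a^-$, hence under all $Q_b^\dagger$. If $\pi$ is the orthogonal projection onto $A'$, this gives $\|Q_b^\dagger\pi\|=\|\pi Q_b\pi\|$. As $B=c$, \eqref{E:moment} yields
\[
c\dim A=\tr(\pi B)=\tr_A\Omega_0-\sum_b\|(1-\pi)Q_b\pi\|^2 .
\]
These are ordinary traces, so $\tr_A\Omega_1=0$ by the antisymmetry of $\sum b\otimes Jb$. Therefore $c\dim A=\tr_A\Omega=\tr_A\Omega_0$, and every $Q_b$ preserves $A'$. Thus $A'$ and its orthogonal complement are graded submodules. Induction on $\dim M$ finishes the proof.
\end{proof}

\subsection{The Casimir Flow}\label{SS:flow}
The next result places us in the setting of Section~\ref{SS:schmid}.

\begin{prop}\label{P:flow}
If $(S,F)$ is a Hodge structure on $M$, then so is $(S,e^{t\Omega}F)$ for all $t\ge0$.
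\end{prop}

\begin{proof}
Since $\Omega$ commutes with $G$, we need only show that $F_t=e^{t\Omega}F$ is polarized. This is an open condition. So it suffices to assume it on $[0,t_0)$ and prove it at $t_0<\infty$.

For $t<t_0$ decompose $\Omega=\Omega_t^-+B_t+\Omega_t^+$ using the Hodge structure $F_t$, and put $Z_t=\Omega_t^--\Omega_t^+$. By \eqref{E:moment} this operator is skew-adjoint for $S$. It is even and commutes with $G_{\0}$. The solution of $g'=Z_tg$, $g(0)=1$, therefore preserves $S$ and commutes with $G_{\0}$. The operator $h=g^{-1}e^{t\Omega}$ satisfies
\[
h'=h\,e^{-t\Omega}(\Omega-Z_t)e^{t\Omega},
\]
and $\Omega-Z_t$ preserves $F_t$. Hence $h$ preserves $F$, that is, $F_t=g(t)F$.

Now conjugate the action of $\fg$ by $g(t)^{-1}$. We obtain a family of actions for each of which the original grading and product form a Hodge structure. Let $a,Q_b,B,\Omega^\pm,Z$ denote the conjugated operators, so that $a'=[a,Z]$ and $g'=gZ$. The degree one part of $[a,\Omega]=0$ is $[a^+,B]+[a^-,\Omega^+]=0$. Hence
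\[
Q_b'=[Q_b,B].
\]
Since $\Omega_0$ is constant, \eqref{E:moment} gives
\[
\frac{d}{dt}\tr B^2=-4\sum_b\|[Q_b,B]\|^2\le0 .
\]
Thus the self-adjoint operator $B$ is bounded, and the $Q_b$ grow at most exponentially. Consequently $Z$ is bounded on $[0,t_0)$, and $g(t)$ converges to an isometry $g(t_0)$ of $S$. The filtration $F_{t_0}=g(t_0)F$ is therefore polarized.
\end{proof}

\begin{theorem}\label{T:chevalley}
Let $G$ be as in Section~\ref{SS:notation}.
\begin{itemize}
\item[(a)] Every simple $G$-module admits a Hodge structure. Hence all summands of tensor products of simple modules are pure.
\item[(b)] If $M$ is pure, then every $\gr_jM$ is semisimple.
\item[(c)] If $M\ne0$ is pure and the largest Jordan block of $\Omega$ on $M$ has size $r+1$, then $M$ has Loewy length $2r+1$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $M$ have a Hodge structure. By Proposition~\ref{P:flow} we may apply (S1). The filtration $F_\infty$ is stable under $G_{\0}$ and $\Omega-N$, and $aF_\infty^p\subseteq F_\infty^{p-1}$. The form $S(-,N^j-)$ satisfies \eqref{E:SF}. So each $P_j$ has a Hodge structure, and the eigenspaces of $\Omega$ in $P_j$ are graded submodules. By Lemma~\ref{L:scalar}, $P_j$ is a sum of simple modules with Hodge structures. Each $\gr_jM$ is a direct sum of modules $N^lP_{j+2l}$. This proves (b), since $W$ is compatible with direct sums. It also proves (a), since every simple module is a composition factor of a tensor module.

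For (c), part (b) bounds the Loewy length by $2r+1$. For the opposite bound we may replace $G$ by its identity component, which does not change radicals. Simple modules then have no self-extensions, because a lift of a highest weight vector generates a complement. So $N$ maps each indecomposable projective, and hence each module, into the square of its radical. Thus $0\ne N^rM\subseteq\rad^{2r}M$.
\end{proof}

The proof also shows that, with the grading of (S1), each eigenspace of $\Omega$ in $\gr_jM$ has a Hodge structure.

\subsection{Radical Morphisms}
The following elementary form of the K\"ahler identities will be used twice. Brackets of odd operators are anticommutators.

\begin{lemma}\label{L:kahler}
Let $C$ be a finite dimensional Hilbert space, or a complex of such spaces, with an orthogonal grading $\bigoplus C_p$ and a differential $d=d^++d^-$, where $d^\pm$ changes $p$ by $\pm1$. Assume that the operators $\Delta^\pm=[d^\pm,(d^\pm)^\dagger]$ are equal, and let $\HH$ be their kernel. Then $\HH$ is graded, $\ker d=\HH\oplus\im d$ orthogonally, and $d$ is strict for the two filtrations defined by the grading.
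\end{lemma}

\begin{proof}
We have $(d^\pm)^2=0$, and $\HH$ is isomorphic to the cohomology of both $d^+$ and $d^-$. It is killed by $d$ and $d^\dagger$, so it embeds in the cohomology of $d$. But $d^+$ and $d^-$ are the associated graded differentials for the two filtrations. So the cohomology of $d$ is at most as large as theirs, and equality means that $d$ is strict.
\end{proof}

A morphism is \emph{radical} if none of its components between indecomposable summands is an isomorphism.

\begin{prop}\label{P:radical}
A radical morphism between pure modules induces zero on $\gr$.
\end{prop}

\begin{proof}
First let $A,A'$ have Hodge structures, with $\Omega$ acting on both by the same scalar. Let $C^l(A,A')$ be the space of $G_{\0}$-equivariant homogeneous polynomial maps $\fg_{\1}\to\Hom_\C(A,A')$ of degree $l$. For $a\in\fg$ put $\lambda_a\varphi=a\varphi$ and $\varrho_a\varphi=(-1)^{\bar a\bar\varphi}\varphi a$. Let $\xi_b$ be the coordinates on $\fg_{\1}$ and $\partial_b$ the partial derivatives. Set
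\[
d=\sum_b\xi_b(\lambda_b-\varrho_b),\qquad d^\sharp=\sum_b\partial_b(\lambda_{Jb}+\varrho_{Jb}).
\]
Here $d$ is the differential of relative cohomology, defined for any pair of modules, and the even part of $H^0$ is $\Hom_G(A,A')$. We have
\[
[d,d^\sharp]=\sum_{b,c}\xi_b\partial_c\,(\lambda+\varrho)_{[b,Jc]}+\sum_b(\lambda_{Jb}+\varrho_{Jb})(\lambda_b-\varrho_b).
\]
Invariance of \eqref{E:tensor} gives $\sum_cc\otimes[a,Jc]=-\sum_e\epsilon_e[e,a]\otimes e^\dagger$ for odd $a$. So the first sum sends an equivariant $\varphi$ to
\[
-\sum_e\epsilon_e(\lambda+\varrho)_{e^\dagger}(\lambda-\varrho)_e\varphi=\varphi\Omega_0-\Omega_0\varphi .
\]
By antisymmetry the second sum sends $\varphi$ to $\varphi\Omega_1-\Omega_1\varphi$. Hence $[d,d^\sharp]=0$.

Grade $C(A,A')$ by the degree of the values of $\varphi$, and use the product on polynomials for which $\xi_b^\dagger=\partial_b$. Then $(d^+)^\dagger=(d^\sharp)^-$ and $(d^-)^\dagger=-(d^\sharp)^+$. The degree zero part of $[d,d^\sharp]=0$ is therefore $\Delta^+=\Delta^-$. By Lemma~\ref{L:kahler}, $d$ is strict.

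To prove the proposition it suffices to show that $\rad\End_G(M)$ kills $\gr M$ when $M$ has a Hodge structure. Let $M^c$ be the generalized eigenspaces of $\Omega$. Give $\bigoplus_cC(M^c,M^c)$ the filtrations induced by $W$, $F_\infty$ and $\bar F_\infty$. Its $W$-graded pieces are sums of complexes $C(\gr_lM^c,\gr_{l'}M^c)$, so (S4) applies. It follows that the image $E$ of $\End_G(M)$ in $\prod_j\End(\gr_jM)$ is graded.

Since $E$ commutes with $N$, it acts faithfully on $\bigoplus P_j$. By \eqref{E:SF} it is stable under taking adjoints for the forms $S(-,N^j-)$. On a homogeneous element this adjoint agrees up to sign with the adjoint for the Hodge product. Thus $E$ is a self-adjoint algebra of operators on a Hilbert space. It is therefore semisimple, as required.
\end{proof}

\subsection{A Product Formula}\label{SS:product}
Fix $s\ge1$. Define a $\Z[u]$-multilinear map $\mu:K_u(G)^s\to K_u(G)$ on simple modules by
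\[
\mu([L_1],\dots,[L_s])=[L_1\otimes\dots\otimes L_s]_u .
\]
Let $A_1,\dots,A_s$ be pure, and write $A=A_1\otimes\dots\otimes A_s\cong\bigoplus_XX\otimes E_X$, with the $X$ indecomposable and pairwise non-isomorphic. Let $N'\in\End_G(A)$ be the sum of the operators $N$ of the $s$ factors. Modulo the radical of $\End_G(A)$ it equals $\bigoplus1\otimes N_X$, where $N_X$ is a nilpotent operator on $E_X$.

\begin{theorem}\label{T:product}
With this notation,
\[
\mu([A_1]_u,\dots,[A_s]_u)=\sum_X\ch(N_X)\,[X]_u .
\]
\end{theorem}

\begin{proof}
Let $\Omega'$ be the Casimir element of $G^s$ and $\Omega''$ that of the diagonal copy of $G$. They commute on $A$, and have nilpotent parts $N'$ and $N''$. Suppose first that the $A_i$ have Hodge structures. Applying Proposition~\ref{P:flow} to $G^s$ and then to $G$ shows that $e^{t''\Omega''}e^{t'\Omega'}F$ is polarized for $t',t''\ge0$. So (S3) applies, in either order. Its conclusion passes to $G^s$-summands, and hence holds for all pure $A_i$. Computing the layers of $W(N'+N'')$ in two ways gives
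\[
\sum_{j,l}v^{j+l}\big[\gr_l^{W(N'')}\gr_j^{W(N')}A\big]=\sum_{j,l}v^{j+l}\big[\gr_j^{W(N')}\gr_l^{W(N'')}A\big].
\]
We have $\gr^{W(N')}A=\bigotimes\gr A_i$, and each $\gr A_i$ is semisimple. So the left side is $\mu([A_1]_u,\dots,[A_s]_u)$. By Proposition~\ref{P:radical}, $N'$ acts on $\gr^{W(N'')}A=\bigoplus\gr X\otimes E_X$ as $\bigoplus1\otimes N_X$. So the right side is $\sum\ch(N_X)[X]_u$.
\end{proof}

\section{Classification of Indecomposable Summands for \texorpdfstring{$\OSp(m|2n)$}{OSp(m|2n)}}\label{S:class}

\subsection{The Duflo--Serganova Functor}\label{SS:DS}
From now on $G=\OSp(V)=\OSp(m|2n)$. Its \emph{defect} is $\min(\lfloor m/2\rfloor,n)$. If the defect is zero, then $\FF(G)$ is semisimple. Otherwise choose a $\kappa$-stable orthogonal decomposition $V=V_{(1)}\oplus V'$ with $\dim V_{(1)}=2|2$, and an odd root vector $x\in\mathfrak{osp}(V_{(1)})$. Then $[x,x]=0$, and $x$ is acyclic on $V_{(1)}$. The rule $DM=\ker x/\im x$ defines a symmetric monoidal functor $\FF(G)\to\FF(\OSp(V'))$ with $DV=V'$.

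A module $M$ is projective if and only if $DM=0$. Indeed, by \cite{DS} and \cite[Section 10]{GHSS}, $M$ is projective exactly when every nonzero self-commuting odd element is acyclic on it. Those which are not acyclic form a closed $G_{\0}$-stable subset of $\mathbb P(\fg_{\1})$, and the orbit of $x$ is the only closed orbit there.

\begin{prop}\label{P:DS}
Let $M\in\FF(G)$.
\begin{itemize}
\item[(a)] The operator induced by $\Omega$ on $DM$ is the Casimir element of $\OSp(V')$.
\item[(b)] If $M$ is pure, so is $DM$. If $M$ is simple, then $DM$ is semisimple.
\item[(c)] If $M$ is pure, then $W_jM\cap\ker x$ maps into $W_j(DM)$.
\end{itemize}
\end{prop}

The semisimplicity in (b) was first proved by Gorelik and Heidersdorf \cite{GH}.

\begin{proof}
(a) The orthogonal complement $\mathfrak c$ of $\mathfrak{osp}(V')$ in $\fg$ is a summand of $V_{(1)}\otimes V$, so it is acyclic for $x$. The difference of the two Casimir elements comes from a cycle in $\mathfrak c\otimes\mathfrak c$. It is therefore a supercommutator with $x$.

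(b) We may assume that $M$ has a Hodge structure. The element $z=[x,Jx]$ lies in $\fg_{\0}$ and commutes with $x$. Comparing degrees shows that it acts as $\Delta^+-\Delta^-$, in the notation of Lemma~\ref{L:kahler} for $d=x$. In particular $z$ is self-adjoint and commutes with $x^\pm$ and their adjoints. On the nonzero eigenspaces of $z$ the operator $x$ is acyclic, and on $\ker z$ the lemma applies. So orthogonal projection identifies $DM$ with a graded subspace $\HH$ killed by $x$ and $Jx$. The action of $\mathfrak{osp}(V')$ on $\HH$ is the compression of its action on $M$, and hence $\HH$ has a Hodge structure. If $M$ is simple, then $DM$ is semisimple by (a) and Lemma~\ref{L:scalar}.

(c) Apply the construction in (b) to $F_t$. The resulting form $S$ on $DM$ is independent of $t$, because $\im x$ is $S$-orthogonal to $\ker Jx$. The resulting filtration is the image of $F_t\cap\ker x$. By (a), these Hodge structures form the Casimir flow on $DM$. The Hodge norm of a class is at most that of any representative. Now apply (S2) to $M$ and to $DM$.
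\end{proof}

\subsection{The Supergroups \texorpdfstring{$H_k$}{Hk}}
Fix $k$ between $0$ and the defect. Iterating the construction gives $V=V_{(1)}\oplus\dots\oplus V_{(k)}\oplus V'$ and a subgroup
\[
K\times G'=\OSp(2k|2k)\times\OSp(V')\subseteq G.
\]
The superspace $D^kM$ depends only on the restriction of $M$ to $K$, and this restriction is pure if $M$ is.

\begin{lemma}
The functor $D^k$ kills negligible morphisms between pure $K$-modules.
\end{lemma}

\begin{proof}
By duality it suffices to consider a morphism $\C\to M$ which is not split. By Proposition~\ref{P:radical} its image lies in $W_{-1}M$. By Proposition~\ref{P:DS}(c) its image in $D^kM$ lies in $W_{-1}(D^kM)$. This is zero, since $D^kM$ is a module for the trivial group.
\end{proof}

The quotient of the category of pure $K$-modules by the negligible morphisms is semisimple \cite{AK}, and $D^k$ is a super fiber functor on it. By Tannaka duality \cite{De2} the quotient is the representation category of a linearly reductive affine supergroup scheme $\Gamma_k$. The space of $\Gamma_k$-invariants in $D^kM$ is the image of $M^K$. If $M$ is a pure $G$-module, then $D^kM$ is a $\Gamma_k\times G'$-module, because $G'$ commutes with $K$.

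For a simple $G$-module $L$, Proposition~\ref{P:DS}(b) gives
\begin{equation}\label{E:branch}
D^kL\cong\bigoplus_{L'}U(L,L')\boxtimes L',
\end{equation}
where $L'$ runs over the simple $G'$-modules and each $U(L,L')$ is a $\Gamma_k$-module. Let $H_k$ be the quotient of $\Gamma_k$ whose representation category is generated by the $U(L,L')$. This family is closed under duals, so every irreducible $H_k$-module occurs in a tensor product of its members.

\subsection{Lifting Homomorphisms}
If $R$ is a finite direct sum of modules $V^{\otimes r}$ and $\Pi V^{\otimes r}$, let $R'\subseteq R^K$ be the same sum formed from $V'$. It maps isomorphically onto $D^kR$.

\begin{lemma}\label{L:span}
For every $M\in\FF(G)$ there is a morphism $f:R\to M$, with $R$ as above, such that $f(R')=M^K$.
\end{lemma}

\begin{proof}
By taking sums and parity shifts it suffices to reach one even vector $w\in M^K$. Projective $G'$-modules are tensor modules, so there is a $\GL(V')$-module $Z$ and a surjection of $G'$-modules $\pi:Z\to M^K$. Choose an even $z$ with $\pi(z)=w$.

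View $\Hom_\C(V',V)$ as an affine superscheme, and let $\iota$ be the inclusion. Let $Y$ be the open subscheme of maps along which the form on $V$ pulls back to a nondegenerate form. It is defined by inverting the $G$-invariant polynomial $q$ which is the product of the determinants of the two diagonal blocks of the Gram matrix. The orbit map
\[
G\times\GL(V')\to Y,\qquad(g,\gamma)\mapsto g\iota\gamma,
\]
is surjective on tangent spaces, and on closed points by Witt's theorem. So $Y$ is the quotient by the stabilizer $K\times G'$. Hence $\phi(g\iota\gamma)=g\pi(\gamma z)$ defines a $G$-equivariant morphism $\phi:Y\to M$ with $\phi(\iota)=w$.

For large $l$ the map $q^l\phi$ is polynomial. Its homogeneous components are $G$-linear maps $(V\otimes V'^*)^{\otimes r}\to M$, with $G$ acting trivially on $V'^*$. Its value at $\iota$ is a nonzero multiple of $w$, and is the sum of the images of the vectors $\iota^{\otimes r}\in(V'\otimes V'^*)^{\otimes r}$.
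\end{proof}

\begin{prop}\label{P:full}
Let $X$ and $Y$ be pure $G$-modules. If $D^kX$ or $D^kY$ is projective over $G'$, then the map
\[
\Hom_G(X,Y)\to\Hom_{\Gamma_k\times G'}(D^kX,D^kY)
\]
is surjective.
\end{prop}

\begin{proof}
Put $M=X^*\otimes Y$. Then $D^kM$ is projective over $G'$, and so is its summand $(D^kM)^{\Gamma_k}$. Lemma~\ref{L:span} gives $f:R\to M$ such that $D^kf$ maps $R'$ onto this summand. The surjection splits, so every $G'$-invariant in $(D^kM)^{\Gamma_k}$ com" + "" + "es from a $G'$-invariant in $R'$. By the first fundamental theorem \cite{LZ}, invariants in $R'$ are spanned by permuted tensor powers of the copairing of $V'$. They therefore lift to $G$-invariants in $R$, to which we apply $f$.
\end{proof}

\subsection{The Classification}
Let $\mathcal T$ be the category of finite direct sums of summands of tensor products of simple $G$-modules. For simple modules $L_1,\dots,L_s,L$ over an orthosymplectic supergroup, let $p(L_1,\dots,L_s;L)$ be the multiplicity of $P(L)$ as a summand of $L_1\otimes\dots\otimes L_s$. These integers will be computed in Section~\ref{S:proj}.

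\begin{theorem}\label{T:class}
Let $G=\OSp(m|2n)$. Consider triples $(k,\rho,L')$, where $0\le k\le\min(\lfloor m/2\rfloor,n)$, $\rho$ is an irreducible $H_k$-module, and $L'$ is a simple $\OSp(m-2k|2n-2k)$-module.
\begin{itemize}
\item[(a)] For each triple there is a unique indecomposable module $X=X(k,\rho,L')$ in $\mathcal T$ with $D^kX\cong\rho\boxtimes P(L')$. This gives a bijection between triples and indecomposable objects of $\mathcal T$.
\item[(b)] For simple $G$-modules $L_1,\dots,L_s$, the multiplicity of $X(k,\rho,L')$ as a summand of $L_1\otimes\dots\otimes L_s$ is
\[
\sum_{L_1',\dots,L_s'}[\,U(L_1,L_1')\otimes\dots\otimes U(L_s,L_s'):\rho\,]\;p(L_1',\dots,L_s';L').
\]
\end{itemize}
\end{theorem}

\begin{proof}
Let $X\in\mathcal T$ be indecomposable, and let $k$ be maximal with $D^kX\ne0$. By Section~\ref{SS:DS} this is the only $k$ for which $D^kX$ is nonzero and projective. By Proposition~\ref{P:full}, $\End_{\Gamma_k\times G'}(D^kX)$ is a quotient of the local algebra $\End_G(X)$. Hence $D^kX\cong\rho\boxtimes P(L')$ with $\rho$ irreducible, and $\rho$ is an $H_k$-module by \eqref{E:branch}.

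The multiplicity of $X$ as a summand of a pure module $M$ is the rank of the composition pairing
\[
\Hom_G(M,X)\times\Hom_G(X,M)\to\End_G(X)/\rad=\C .
\]
By Proposition~\ref{P:full}, applying $D^k$ does not change this rank. Thus
\begin{equation}\label{E:mult}
(\text{multiplicity of $X$ in $M$})=(\text{multiplicity of $\rho\boxtimes P(L')$ in $D^kM$}).
\end{equation}
In particular $X$ is determined by its triple. Since $D^k$ is monoidal, \eqref{E:mult} and \eqref{E:branch} give the formula in (b).

It remains to realize a given triple. Choose a tensor product $M$ of simple modules such that $D^kM$ has a nonzero $\rho$-isotypic part $\rho\boxtimes M'$. The $G'$-module $M'^*\otimes P(L')$ is projective, so it is a summand of some $R'$. The map $\End_G(R)\to\End_{G'}(R')$ is onto \cite{LZ}, and idempotents lift. So $M'^*\otimes P(L')\cong D^kT$ for a tensor module $T$, with $\Gamma_k$ acting trivially. Now $D^k(M\otimes T)$ is projective and has $\rho\boxtimes P(L')$ as a quotient, hence as a summand. Some indecomposable summand of $M\otimes T$ therefore has the given triple.
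\end{proof}

We can now compare the classification with the tensor ideals considered in \cite{BKN}. They see only the first entry of the triple.

\begin{cor}
A module $X=X(j,\rho,L')$ lies in the additive tensor ideal of $\mathcal T$ generated by $Y=X(k,\rho',L'')$ if and only if $j\le k$. In particular, the thick tensor ideal generated by $Y$ in the stable category depends only on $k$.
\end{cor}

\begin{proof}
If $j>k$, then $D^j$ kills $Y$ but not $X$. If $j\le k$, then $D^j(Y\otimes Y^*\otimes X)$ maps onto the projective module $D^jX$. So $X$ is a summand of $Y\otimes Y^*\otimes X$ by \eqref{E:mult}.
\end{proof}

\section{Projective Summands}\label{S:proj}

\subsection{Tensor Modules}\label{SS:tensormodules}
Fix $\delta\in\Z$, and put $G_n=\OSp(\delta+2n|2n)$ for all $n\ge0$ with $\delta+2n\ge0$. The first of these groups has defect zero, and $D$ takes $G_n$-modules to $G_{n-1}$-modules. Let $\sigma$ be the character of $G_n$ extending the determinant of $\operatorname{O}(\delta+2n)$.

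The indecomposable objects of Deligne's category $\operatorname{Rep}(\operatorname{O}_\delta)$ are labelled by partitions $\nu$. Let $R_n(\nu)\in\FF(G_n)$ be their images. By \cite{LZ} the functor to $\FF(G_n)$ is full. So the nonzero $R_n(\nu)$ are the indecomposable tensor modules, listed without repetition. For fixed $\nu$ and large $n$ we have $R_n(\nu)\ne0$ \cite{CH}. Moreover $DR_n(\nu)\cong R_{n-1}(\nu)$. Hence, by Section~\ref{SS:DS}, $R_n(\nu)$ is projective for the least $n$ for which it is nonzero.

Our recursion has two inputs.
\begin{itemize}
\item[(1)] The multiplicities $c^\nu_{\nu_1\dots\nu_s}$ for tensor products of indecomposable objects in $\operatorname{Rep}(\operatorname{O}_\delta)$. They are determined in \cite{CH}.
\item[(2)] The classes $[R_n(\nu)]_u$. The modules $R_n(\nu)$ are rigid, and their Loewy layers are given by cup diagram combinatorics \cite{HNS}. By Theorem~\ref{T:chevalley}, $W$ is a semisimple filtration of minimal length. So $[R_n(\nu)]_u$ is the generating function of the Loewy layers, centered at the middle one.
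\end{itemize}

\begin{lemma}\label{L:basis}
The classes $[R_n(\nu)]_u$ and $[\sigma\otimes R_n(\nu)]_u$ span $K_u(G_n)$ over $\Z[u]$.
\end{lemma}

\begin{proof}
Put $l=\lfloor\delta/2\rfloor+n$. Use the standard Borel subalgebra, in which the $n$ symplectic coordinates precede the $l$ orthogonal ones. Up to tensoring with $\sigma$, the simple modules are labelled by the partitions $\lambda$ with $\lambda_{n+1}\le l$. The label $\lambda$ corresponds to the highest weight
\[
\lambda^\natural=(\lambda_1,\dots,\lambda_n\mid\max(\lambda_1'-n,0),\dots,\max(\lambda_l'-n,0)),
\]
where $\lambda'$ is the transpose; see \cite[Section 2.1]{CW}.

Apply the Schur functor $\mathbb S_{\lambda'}$ to $V$. Every weight of $\mathbb S_{\lambda'}V$ has coordinate sum at most $|\lambda|$. The weights with sum $|\lambda|$ make up $\mathbb S_{\lambda'}V_+$, where $V_+$ is the sum of the positive weight spaces of $V$. This is a simple $\mathfrak{gl}(V_+)$-module of highest weight $\lambda^\natural$. So $\mathbb S_{\lambda'}V$ has exactly one composition factor with label $\lambda$, and its coefficient in $[\mathbb S_{\lambda'}V]_u$ is $1$. Every other factor has a label of smaller size, or of the same size and lower highest weight. Since $\mathbb S_{\lambda'}V$ is a tensor module, the lemma follows by unitriangularity.
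\end{proof}

\subsection{Degree Bounds}
For a simple module $L$, let $r(L)$ be the largest $r$ with $N^rP(L)\ne0$. This is the degree of $[P(L)]_u$, so it can be read from input (2).

\begin{lemma}\label{L:degree}
Let $M\in\FF(G_n)$ and let $L$ be simple.
\begin{itemize}
\item[(a)] The coefficient of $[L]$ in $[M]_u$ has degree at most $r(L)$. The coefficient of $u^{r(L)}[L]$ is the multiplicity of $P(L)$ as a summand of $M$.
\item[(b)] Let $\xi=\sum_{L'}q_{L'}[P(L')]_u$ be a finite sum with $q_{L'}\in\Z[u]$. If $q_L\ne0$ has maximal degree among the $q_{L'}$, then the coefficient of $[L]$ in $\xi$ has the same leading term as $u^{r(L)}q_L$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $r=r(L)$. The submodule $N^rP(L)$ is the lowest layer of $W$, so it is semisimple by Theorem~\ref{T:chevalley}. It is therefore the socle of $P(L)$, which is simple. So a homomorphism $f:P(L)\to M$ satisfies $N^rf\ne0$ exactly when it is injective, and in that case it splits. Thus the Jordan blocks of $N$ on the space of such homomorphisms have size at most $r+1$, and there is one of size $r+1$ for each summand $P(L)$ of $M$. This proves (a). Part (b) follows by applying (a) to each $P(L')$.
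\end{proof}

\subsection{The Recursion}
We can now determine the integers needed in Theorem~\ref{T:class}.

\begin{theorem}\label{T:recursion}
Fix $\delta$ and $s$. There are unique polynomials $c^\nu_{\nu_1\dots\nu_s}(u)\in\Z[u]$, zero for all but finitely many $\nu$ when $\nu_1,\dots,\nu_s$ are fixed, and unique $\Z[u]$-multilinear maps $\mu_n:K_u(G_n)^s\to K_u(G_n)$, with the following properties.
\begin{itemize}
\item[(i)] $c^\nu_{\nu_1\dots\nu_s}(2)=c^\nu_{\nu_1\dots\nu_s}$.
\item[(ii)] Each $\mu_n$ commutes with tensoring by $\sigma$ in each variable, and
\[
\mu_n\big([R_n(\nu_1)]_u,\dots,[R_n(\nu_s)]_u\big)=\sum_\nu c^\nu_{\nu_1\dots\nu_s}(u)\,[R_n(\nu)]_u .
\]
\item[(iii)] For simple $G_n$-modules $L_1,\dots,L_s,L$, the coefficient of $[L]$ in $\mu_n([L_1],\dots,[L_s])$ has degree at most $r(L)$.
\end{itemize}
Moreover $\mu_n([L_1],\dots,[L_s])=[L_1\otimes\dots\otimes L_s]_u$, and $p(L_1,\dots,L_s;L)$ is the coefficient of $u^{r(L)}[L]$ in this class.
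\end{theorem}

\begin{proof}
For existence, let $\mu_n$ be the map of Section~\ref{SS:product}. If $X=R_n(\nu)\ne0$, let $c^\nu_{\nu_1\dots\nu_s}(u)$ be the polynomial $\ch(N_X)$ attached to $R_n(\nu_1)\otimes\dots\otimes R_n(\nu_s)$. We check that it does not depend on $n$. The functor $D$ is monoidal and full on tensor modules, so it identifies the multiplicity spaces of $R_n(\nu)$ and $R_{n-1}(\nu)$ whenever the latter is nonzero. By Proposition~\ref{P:DS}(a) it carries $N'$ to $N'$, as required. Now (i) is clear, and (ii) is Theorem~\ref{T:product}. Property (iii) and the formula for $p$ are Lemma~\ref{L:degree}(a).

For uniqueness, let $\tilde c,\tilde\mu$ be a second solution. We show by induction on $n$ that $\tilde\mu_n=\mu_n$, and that $\tilde c^\nu=c^\nu$ whenever $R_n(\nu)\ne0$. By the induction hypothesis and Section~\ref{SS:tensormodules}, the sums in (ii) for the two solutions can differ only in the terms with $R_n(\nu)$ projective. This also holds for the first group, all of whose modules are projective. By (i) the differences of the coefficients are divisible by $u-2$. So for simple $L_1,\dots,L_s$, Lemma~\ref{L:basis} gives
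\begin{equation}\label{E:error}
(\tilde\mu_n-\mu_n)([L_1],\dots,[L_s])=(u-2)\sum_Lq_L[P(L)]_u,\qquad q_L\in\Z[u].
\end{equation}
If some $q_L$ were nonzero, Lemma~\ref{L:degree}(b) would contradict (iii). Hence $\tilde\mu_n=\mu_n$. The same lemma shows that the $[P(L)]_u$ are linearly independent over $\Z[u]$. So the remaining coefficients in (ii) agree as well.
\end{proof}

The proof is an algorithm. Expand the $[L_i]$ as in Lemma~\ref{L:basis} and multiply using (ii), replacing each polynomial not yet known by its value at $u=2$. The error then has the form \eqref{E:error}. Suppose that some coefficient violates (iii). Choose a term $\alpha u^{r(L)+j}[L]$ with $\alpha\ne0$ and $j\ge1$ maximal, and subtract $\alpha(u-2)u^{j-1}[P(L)]_u$. By Lemma~\ref{L:degree}(b) this removes the leading term of $q_L$. After finitely many steps we reach $[L_1\otimes\dots\otimes L_s]_u$. This class lists the semisimple layers of the tensor product and its projective summands. By Theorem~\ref{T:chevalley}(c) it also gives the Loewy length.

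\begin{example}
Let $\delta=0$ and $n\ge1$, and write $R_\nu=[R_n(\nu)]_u$. The module $R_n(2)=S^2V$ has layers $\C,A,\C$ with $A$ simple, so $[A]=R_2-u[\C]$. The decomposition of $S^2V\otimes S^2V$ in Deligne's category gives
\[
\mu_n(R_2,R_2)=c(u)R_2+R_{31}+R_4+R_{22}+R_{11},\qquad c(2)=2 .
\]
Hence
\[
[A\otimes A]_u=(c(u)-2u)R_2+u^2[\C]+R_{31}+R_4+R_{22}+R_{11}.
\]
For $n=1$ we have $r(\C)=1$, and the coefficient of $[\C]$ on the right is $uc(u)-u^2+1$. So (iii) forces $c(u)=u$, and for every $n$
\[
[A\otimes A]_u=(R_{31}-u[A])+R_4+R_{22}+R_{11}.
\]
The module $R_n(3,1)$ has three layers, with head and socle $A$, and the last three tensor modules are simple. So this class does not involve $u$, and $A\otimes A$ is semisimple. For $\OSp(4|4)$ the dimensions are $30^2=420+160+288+32$.
\end{example}

\end{document}
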